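\documentclass[a4paper,11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Pol}{\mathcal{P}}

\begin{document}

\title{Isometric bendings of closed rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Euler's rigidity conjecture asserts that a closed surface in space cannot be bent without stretching. We prove the conjecture for rational surfaces: a compact real algebraic surface has no non-trivial isometric bending through rational immersions in $\R^3$. No assumption is made on the curvature, the genus or the degree. More precisely, a given metric has only finitely many non-congruent rational isometric immersions of each degree. We also prove the conjecture for closed tangent-continuous polynomial splines, and we show that a smooth patch can be bent inside a finite-dimensional space of functions if and only if it is minimal and non-planar.
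\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{isometric immersion} of a Riemannian surface $(M,g)$ is a map $f:M\to\R^3$ with $df\cdot df=g$, and a \emph{bending} is a continuous path of such maps. A bending is \emph{trivial} if all of its members are congruent, i.e.~they differ by isometries of $\R^3$. A sheet of paper has many non-trivial bendings, but can a \emph{closed} surface (one that is compact, connected and without boundary) have any? The conjecture that it cannot goes back to Euler, and for smooth surfaces it is recorded in the problem lists of Yau \cite{yau} and Ghomi \cite{ghomi}.

The classical results in its favour rely on convexity in some form. Cohn-Vossen \cite{cohnvossen} treated surfaces of positive curvature. Alexandrov \cite{alexandrov} treated analytic surfaces whose positively curved part has total curvature $4\pi$, and Nirenberg \cite{nirenberg} extended this to smooth surfaces under further hypotheses. Some regularity is needed, as the Nash--Kuiper theorem \cite{kuiper} supplies an abundance of $C^1$ isometric immersions. Even for analytic tori the metric need not determine the immersion \cite{bonnet}.

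One can also pose Euler's question within a class of surfaces that are each described by finitely many numbers. For piecewise linear surfaces the conjecture is false, by Connelly's flexible sphere \cite{connelly}. For surfaces given by polynomials or rational functions of higher degree, the nearest results we know of concern simpler equations. Farouki and Sakkalis \cite{farouki} proved that a plane curve with a rational unit speed parametrisation by the real line is straight. Cho\"i, Palma, Sanchez-Palencia and Vilari\~no \cite{locking} proved that piecewise polynomial spaces miss the infinitesimal bendings of certain shells.

We shall answer the question for rational immersions of closed surfaces, with no hypothesis on curvature or genus. Each metric has only finitely many such immersions of any given degree, up to congruence, and so every bending through them is trivial (see Theorem \ref{thm:rational} and Corollary \ref{cor:rational}). This is a global phenomenon, since rational bendings of a cylinder do exist. If the denominators are not allowed to move, then there is already a local obstruction: the only patches that bend inside a finite-dimensional space of functions are the non-planar minimal ones (see Theorem \ref{thm:spline}). It follows that closed tangent-continuous polynomial splines cannot be bent as splines, in contrast with polyhedra. We stress that our hypotheses apply to every member of the bending; we make no claim about arbitrary smooth or analytic bendings.

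Our method is to extend a family of immersions to a compact complex curve of parameters and study its poles. Valuations were used in this way for polyhedra by Connelly, Sabitov and Walz \cite{bellows}. For frameworks in the plane, Grasegger, Legersk\'y and Schicho \cite{gls} applied them to the factorisation of a squared edge length into two isotropic coordinates, and we shall apply the same device to Darboux's formula \cite{darboux} for the second fundamental form. The main new step is to show that a curve along which the second fundamental form has a pole is a complex geodesic, and that it is too straight to close up. This has a discrete relative in the zero-sum cycles of flexible polyhedra \cite{zerosum}.

The paper is arranged in the following way. Section \ref{sec:prelim} collects background on algebraic curves and complex isometric immersions. In Section \ref{sec:key} we use valuations to control the mean curvature along an algebraic family. We apply this to splines in Section \ref{sec:spline} and to closed rational surfaces in Section \ref{sec:rational}. Section \ref{sec:questions} describes two cases that our method does not reach.

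\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic curves and valuations}

We need two standard facts about complex algebraic sets. The first is a form of B\'ezout's inequality \cite[Proposition 2.3]{heintz}, and the second is \cite[Lemma, p.~56]{mumford}.

\begin{proposition}\label{prop:ag}
Let $X\subset\C^n$ be the common zero set of some polynomials of degree at most $d$, where $d\geq1$. Then:
\begin{enumerate}[(i)]
\item $X$ has at most $d^n$ irreducible components.
\item Any two distinct points of one irreducible component of $X$ lie on an irreducible algebraic curve in $X$.
\end{enumerate}
\end{proposition}

The function field of an irreducible curve is the field $\C(T)$ of meromorphic functions on a compact connected Riemann surface $T$, and each point of the curve is the image of a point of $T$. Each $t_0\in T$ defines a valuation of $\C(T)$, namely the order of vanishing at $t_0$. An element of $\C(T)$ with no poles is constant.

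\subsection{Complex isometric immersions}

We write $x\cdot y=\sum x_jy_j$ for $x,y\in\C^3$, and we call $x$ \emph{null} if $x\cdot x=0$. Let $(U,g)$ be an oriented smooth Riemannian surface with Gaussian curvature $K$. Given a local positive orthonormal frame $e_1,e_2$, define the $1$-form $\theta$ by $\nabla_\xi e_1=\theta(\xi)e_2$.

\begin{definition}
A \emph{complex isometric immersion} of $(U,g)$ is a smooth map $f:U\to\C^3$ with $df\cdot df=g$. Its \emph{frame} is the matrix $F\in SO(3,\C)$ with columns
\[
E_1:=df(e_1),\qquad E_2:=df(e_2),\qquad N:=E_1\times E_2.
\]
Its \emph{second fundamental form} is the symmetric tensor $h(\xi,\eta):=N\cdot\xi(df(\eta))$, and its \emph{mean curvature} is $H:=\frac12\operatorname{tr}_g h$.
\end{definition}

As for real immersions, we have
\begin{equation}\label{eq:frame}
\begin{aligned}
\xi E_1&=\theta(\xi)E_2+h(\xi,e_1)N,\\
\xi E_2&=-\theta(\xi)E_1+h(\xi,e_2)N,\\
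\xi N&=-h(\xi,e_1)E_1-h(\xi,e_2)E_2,
\end{aligned}
\end{equation}
together with the Gauss equation $\det_g h=K$ and the Codazzi equation, which says that $\nabla h$ is symmetric. The usual derivations use only the non-degeneracy of the bilinear forms involved. They therefore also apply when $U$ is a complex surface, $g$ is a non-degenerate holomorphic metric and $f$ is meromorphic.

\begin{remark}\label{rem:bonnet}
Let $f_1,f_2$ be real isometric immersions of a connected surface, with second fundamental forms $h_1,h_2$. If $h_1=h_2$, then by \eqref{eq:frame} they differ by an orientation-preserving isometry of $\R^3$. Conversely, if they are congruent then $h_1=\pm h_2$.
\end{remark}

The next lemma is the classical argument with the Hopf differential, as used for instance in \cite{lawson}.

\begin{lemma}\label{lem:hopf}
Let $g$ be a smooth metric on a closed triangle $\Delta$, and let $f_1,f_2$ be real smooth isometric immersions of $(\Delta,g)$ with the same mean curvature. If $h_1-h_2$ vanishes on a non-empty open set or on a side of $\Delta$, then $h_1=h_2$.
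\end{lemma}

\begin{proof}
The tensor $h_1-h_2$ is traceless and satisfies the Codazzi equation, so it is the real part of a holomorphic quadratic differential. In the first case the identity theorem applies. In the second, extend $g$ smoothly across the side and extend the differential by zero. The extension is holomorphic by Morera's theorem, and the identity theorem applies again.
\end{proof}

\subsection{Bendings and algebraic families}

We only require a bending $(f_t)_{t\in[0,1]}$ to be continuous in the sense that $t\mapsto f_t(x)$ is continuous for each point $x$.

\begin{lemma}\label{lem:countable}
A bending that meets only countably many congruence classes is trivial.
\end{lemma}

\begin{proof}
For any two points $x,y$, the continuous function $t\mapsto\|f_t(x)-f_t(y)\|$ takes countably many values and so is constant. Two maps into $\R^3$ with the same pairwise distances are congruent.
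\end{proof}

A quotient $P/Q$, with $P$ vector-valued and $Q$ scalar, is isometric exactly when
\begin{equation}\label{eq:iso}
(Q\,dP-P\,dQ)\cdot(Q\,dP-P\,dQ)=Q^4g.
\end{equation}

\begin{definition}
An \emph{algebraic family} on $(U,g)$ consists of a compact connected Riemann surface $T$ and a quotient $f=P/Q$ of finite sums
\[
P(x,t)=\sum_k a_k(t)P_k(x),\qquad Q(x,t)=\sum_k a_k(t)Q_k(x)
\]
that satisfy \eqref{eq:iso}, where $a_k\in\C(T)$ and the maps $P_k:U\to\C^3$, $Q_k:U\to\C$ are smooth. A parameter $t\in T$ is \emph{admissible} if every $a_k$ is finite at $t$ and $Q(\cdot,t)$ has no zero on $U$. We require that an admissible parameter exists, and we write $f_t:=f(\cdot,t)$.
\end{definition}

Derivatives are always taken with respect to $x$. For each $x\in U$, the components of $F(x,\cdot)$ and $h(x,\cdot)$ are elements of $\C(T)$.

Let $V$ be a finite-dimensional real vector space of smooth functions on $U$, with complexification $V_\C$. We define
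\begin{align*}
X(V,g)&:=\{(P,Q)\in V_\C^3\times V_\C:\ \eqref{eq:iso}\text{ holds}\},\\
X_1(V,g)&:=\{P\in V_\C^3:\ dP\cdot dP=g\}.
\end{align*}

\begin{lemma}\label{lem:family}
The sets $X(V,g)$ and $X_1(V,g)$ are algebraic, and they have at most $256^{\dim V}$ and $8^{\dim V}$ irreducible components respectively. Furthermore:
\begin{enumerate}[(i)]
\item If $(P',Q')$ and $(P'',Q'')$ lie in one component of $X(V,g)$, and $Q',Q''$ have no zeros on $U$, then $P'/Q'$ and $P''/Q''$ occur at admissible parameters of one algebraic family whose functions $P_k,Q_k$ have coordinates in $V$.
\item If $P'$ and $P''$ lie in one component of $X_1(V,g)$, then they occur at admissible parameters of one algebraic family with $Q=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a basis of $V$. Evaluating the defining identities at the points of $U$ gives polynomial equations in the coefficients, of degree at most $4$ and $2$ respectively. The bounds follow from Proposition \ref{prop:ag}(i). If the two given points are equal, take a constant family. Otherwise join them by an irreducible curve using Proposition \ref{prop:ag}(ii), and let the $a_k$ be the coordinate functions of that curve (together with the constant $1$ in case (ii)).
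\end{proof}

\section{Valuations and mean curvature}\label{sec:key}

\subsection{Isotropic coordinates of the frame}

Let $f$ be a complex isometric immersion, and put $e_\pm:=e_1\pm ie_2$. For a constant null vector $c\in\C^3$, define
\[
W:=c\cdot(E_1+iE_2),\qquad Z:=c\cdot(E_1-iE_2),\qquad S:=c\cdot N.
\]
As the frame is orthonormal and $c\cdot c=0$, we have
\begin{equation}\label{eq:WZ}
WZ=-S^2.
\end{equation}
The null vectors span $\C^3$, so at any given point we can choose $c$ with $S\neq0$. Then $W$ and $Z$ are also non-zero there.

\begin{lemma}\label{lem:product}
For any complex vector fields $\xi,\eta$, the following holds wherever $S\neq0$:
\begin{equation}\label{eq:product}
h(\xi,e_+)\,h(\eta,e_-)=-\left(\frac{\xi W}{W}+i\theta(\xi)\right)\left(\frac{\eta Z}{Z}-i\theta(\eta)\right).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:frame},
\[
\xi W+i\theta(\xi)W=h(\xi,e_+)S,\qquad \eta Z-i\theta(\eta)Z=h(\eta,e_-)S.
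\]
Multiply these equations and use \eqref{eq:WZ}.
\end{proof}

The immersion enters the right-hand side of \eqref{eq:product} only through logarithmic derivatives. These have non-negative valuation whenever $\xi$ and $\eta$ do not decrease the valuation.

\subsection{Key tools}

\begin{lemma}\label{lem:fixedpole}
Let $f$ be an algebraic family on $(U,g)$ and let $t_0\in T$. Then there is a dense open set of points $x\in U$ for which $H(x,\cdot)h(x,\cdot)$ has no pole at $t_0$.
\end{lemma}

\begin{proof}
It suffices to show that each non-empty open set $O\subset U$ can be shrunk to a non-empty open set of such points. Let $t_*$ be admissible. After shrinking $O$, we may fix a frame $e_1,e_2$ and a null vector $c$ with $S(x,t_*)\neq0$ for all $x\in O$. Then $W$ and $Z$ are quotients of finite sums
\[
\Phi(x,t)=\sum_k b_k(t)\phi_k(x),
\]
with $b_k\in\C(T)$ and $\phi_k$ smooth, such that $\Phi(x,\cdot)\neq0$ for every $x\in O$.

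Let $\nu$ be the valuation at $t_0$ and $\tau$ a local parameter there. Expand $\Phi=\sum_{j\geq j_0}\Phi_j(x)\tau^j$, where $\Phi_{j_0}$ is not identically zero on $O$, and shrink $O$ so that $\Phi_{j_0}$ has no zeros. For each $x\in O$ and each smooth vector field $\xi$ we now have
\[
\nu\big((\xi\Phi)(x,\cdot)\big)\geq j_0=\nu\big(\Phi(x,\cdot)\big).
\]
Do this in turn for the numerators and denominators of $W$ and $Z$. The right-hand side of \eqref{eq:product} then has no pole at $t_0$, for any $x\in O$.

Finally, $h(e_+,e_-)=2H$. Taking $(\xi,\eta)$ to be $(e_+,e_+)$, $(e_-,e_+)$ and $(e_-,e_-)$, the left-hand side of \eqref{eq:product} becomes
\[
2H\,h(e_+,e_+),\qquad 2H\,h(e_+,e_-),\qquad 2H\,h(e_-,e_-).
\]
These are all the components of $2Hh$.
\end{proof}

\begin{definition}
An algebraic family has \emph{no moving poles} if there is a finite set $B\subset T$ such that, for every $x\in U$, the poles of $h(x,\cdot)$ lie in $B$.
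\end{definition}

For example, every family with $Q=1$ has no moving poles.

\begin{proposition}\label{prop:mean}
Let $f$ be an algebraic family with no moving poles, and let $t_1,t_2$ be admissible. Then $f_{t_1}$ and $f_{t_2}$ have the same mean curvature, and their second fundamental forms agree at every point where this mean curvature is non-zero.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:fixedpole} to each point of $B$. For $x$ in a dense open set, $H(x,\cdot)h(x,\cdot)$ has no poles on $T$ and so is constant. Its trace $2H(x,\cdot)^2$ is then constant, and hence so is $H(x,\cdot)$. Thus $H$ and $Hh$ take the same values at $(x,t_1)$ and $(x,t_2)$. By continuity this holds for all $x\in U$.
\end{proof}

\section{Characterising flexible spline surfaces}\label{sec:spline}

Let $M$ be a connected triangulated surface, possibly with boundary, with $m$ triangles. We identify each triangle affinely with a fixed closed triangle $\Delta\subset\R^2$, which gives it an orientation. Let $V$ be a finite-dimensional space of smooth functions on $\Delta$.

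A \emph{$V$-spline} is a continuous map $f:M\to\R^3$ whose restriction to each triangle is an immersion belonging to $V^3$. Its \emph{metric} is the collection of the $m$ induced metrics. It is \emph{tangent-continuous} if, along each interior edge, the outward unit conormals of the two adjacent patches are opposite vectors of $\R^3$. It is \emph{minimal} if $H=0$ on every triangle. Our aim in this section is the following theorem.

\begin{theorem}\label{thm:spline}
With the above notation, the following statements hold.
\begin{enumerate}[(i)]
\item The non-minimal tangent-continuous $V$-splines with a given metric fall into at most $8^{m\dim V}$ congruence classes.
\item If $M$ is closed, then every bending through tangent-continuous $V$-splines is trivial. So is every bending through tangent-continuous polynomial splines of unrestricted degree on the triangulation $M$.
\item A smooth immersion of $\Delta$ belongs to a non-trivial bending with coordinates in some finite-dimensional space of smooth functions if and only if it is minimal and non-planar.
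\end{enumerate}
\end{theorem}

Tangent-continuity cannot be dropped from (ii), since a flexible polyhedron \cite{connelly} is a bending through splines of degree one.

\subsection{Necessary conditions for flexibility}

\begin{lemma}\label{lem:splinecongruent}
Let $f_1,f_2$ be tangent-continuous $V$-splines with the same metric, and suppose $f_1$ is not minimal. Suppose that on each triangle, with metric $g$, the restrictions of $f_1$ and $f_2$ lie in one irreducible component of $X_1(V,g)$. Then $f_1$ and $f_2$ are congruent.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:family}(ii) and Proposition \ref{prop:mean}, on each triangle the two splines have the same mean curvature $H$, and $h_1=h_2$ wherever $H\neq0$. As $f_1$ is not minimal, Lemma \ref{lem:hopf} gives $h_1=h_2$ on at least one whole triangle.

Suppose $h_1=h_2$ on a triangle $\Delta'$, and let $\Delta''$ share an edge with it. For either spline, let $\mathbf{t}$ be the unit tangent of the image of the edge and $\mathbf{n}$ the outward unit conormal of one of the two patches. The normal of this patch is $N=\pm\mathbf{t}\times\mathbf{n}$, where the sign depends only on the chosen orientations. If $\xi$ is the unit tangent of the edge in $M$, then the two components of $h(\xi,\cdot)$ are $N\cdot\xi\mathbf{t}$ and $N\cdot\xi\mathbf{n}$. By tangent-continuity, passing to the other patch changes these components only by signs, and the signs are the same for both splines.

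Hence $(h_1-h_2)(\xi,\cdot)=0$ along this side of $\Delta''$. As $h_1-h_2$ is symmetric and traceless, it vanishes on that side, and so on all of $\Delta''$ by Lemma \ref{lem:hopf}. Since $M$ is connected, $h_1=h_2$ on every triangle.

By Remark \ref{rem:bonnet}, on each triangle $f_2$ is obtained from $f_1$ by an orientation-preserving isometry of $\R^3$. The isometries of two adjacent triangles agree at a point of the common edge and on the vectors $\mathbf{t},\mathbf{n}$ there, so they are equal.
\end{proof}

\begin{lemma}\label{lem:notminimal}
If $M$ is closed, then no tangent-continuous $V$-spline is minimal.
\end{lemma}

\begin{proof}
On a minimal patch the coordinates of $f$ are harmonic, so the Laplacian of $f\cdot f$ equals $4$. By the divergence theorem, twice the area of the patch is the integral of $f\cdot\mathbf{n}$ over its boundary. When we sum over the triangles these integrals cancel, so the total area would be zero.
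\end{proof}

\subsection{Constructing bendings of minimal patches}

The construction we need is the classical associated family.

\begin{lemma}\label{lem:associate}
Every non-planar minimal immersion $f$ of $\Delta$ belongs to a non-trivial bending with coordinates in a space of dimension at most $6$.
\end{lemma}

\begin{proof}
Let $R_t$ be the rotation of the tangent planes of $(\Delta,g)$ through the angle $t$. As $f$ is harmonic, $df\circ R_{\pi/2}=df^*$ for some map $f^*$. The map $f_t:=(\cos t)f+(\sin t)f^*$ has $df_t=df\circ R_t$. It is therefore isometric, with the same normal as $f$, and its second fundamental form is $h(\xi,R_t\eta)$. Since $h\neq0$, this differs from $\pm h$ for $0<t<\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spline}]
(i): By Lemma \ref{lem:family}, there are at most $8^{m\dim V}$ ways to choose a component for each triangle. Now apply Lemma \ref{lem:splinecongruent}.

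(ii): By (i) and Lemma \ref{lem:notminimal}, a bending of either kind meets only countably many congruence classes. Now apply Lemma \ref{lem:countable}.

(iii): One direction is Lemma \ref{lem:associate}. Conversely, let $(f_t)$ be a non-trivial bending in $V^3$. As $V$ is finite-dimensional, it is a continuous path in $V^3$. The interval $[0,1]$ is partitioned into finitely many closed sets: one where $f_t$ is minimal, and one for each of the classes in (i). Only one of these sets is non-empty, so every $f_t$ is minimal. If some $f_t$ were planar, then $K=H=0$ for all $t$. Thus $h=0$ for all $t$, and the bending would be trivial.
\end{proof}

\section{Rigidity of closed rational surfaces}\label{sec:rational}

We now allow the denominator to vary. Given a space $V$ of functions on a surface $M$, we call a map $M\to\R^3$ \emph{$V$-rational} if it equals $P/Q$ for some $P\in V^3$ and some $Q\in V$ with no zeros on $M$. The main result of the paper is the following.

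\begin{theorem}\label{thm:rational}
Let $M$ be a closed real-analytic surface with a Riemannian metric $g$, and let $V$ be a finite-dimensional space of real-analytic functions on $M$. Then the $V$-rational isometric immersions of $(M,g)$ fall into at most $256^{\dim V}$ congruence classes.
\end{theorem}

\begin{corollary}\label{cor:rational}
Let $M\subset\R^n$ be a closed real-analytic surface, for instance a compact component of a non-singular real algebraic surface. Let $(f_t)$ be a bending of $M$ in $\R^3$ such that each $f_t$ is the restriction of a rational map whose denominator has no zeros on $M$. Then $(f_t)$ is trivial.
\end{corollary}

The corollary covers spheres given by finite sums of spherical harmonics, tori given by trigonometric polynomials, and quotients of either.

By Proposition \ref{prop:mean}, our task is to rule out moving poles. Until the proof of Theorem \ref{thm:rational} we assume that $M$ is oriented and $g$ is analytic. Fix a connected complexification $M_\C$ of $M$ \cite{whitney}, small enough that $g$, its area form and the members of $V$ extend holomorphically and $g$ stays non-degenerate.

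The unparametrised complex geodesics of $M_\C$ are the projections of the leaves of a non-singular holomorphic foliation of the projectivised tangent bundle, and they are immersed curves. As $M_\C$ has dimension two, every curve with null tangent is a geodesic.

\subsection{Necessary conditions for a pole}

In this subsection $f=P/Q$ is a single map, where $(P,Q)\in X(V,g)$ and $Q$ is not identically zero; we do allow $Q$ to have zeros on $M$. Then $h$ is a meromorphic tensor on $M_\C$. We write $\Pol(f)$ for the set of points where $h$ is not holomorphic. It is an analytic subset of $\{Q=0\}$, and it is either empty or of pure dimension one.

Near a smooth non-null curve we can use Fermi coordinates $(s,\rho)$, in which the curve is $\{\rho=0\}$ and
\begin{equation}\label{eq:fermi}
g=G^2ds^2+d\rho^2,\qquad G(s,0)=1.
\end{equation}
We take $e_1=\partial_s/G$ and $e_2=\partial_\rho$, so that $\theta(\partial_s)=-G_\rho$. If $h=\alpha\,ds^2+2\beta\,ds\,d\rho+\chi\,d\rho^2$, then the Gauss and Codazzi equations are
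\begin{align}
\alpha\chi-\beta^2&=KG^2,\label{eq:gauss}\\
\alpha_\rho-\beta_s&=\frac{G_\rho}{G}\alpha-\frac{G_s}{G}\beta+GG_\rho\chi,\label{eq:cod1}\\
\beta_\rho-\chi_s&=-\frac{G_\rho}{G}\beta.\label{eq:cod2}
\end{align}

\begin{lemma}\label{lem:straight}
Let $s$ range over a disc or an annulus and $\rho$ over a disc about $0$. Let $g$ be as in \eqref{eq:fermi}, with $G$ holomorphic and nowhere zero. Suppose a meromorphic isometric immersion is holomorphic for $\rho\neq0$, and that $h$ has a pole along $\{\rho=0\}$. Then $\alpha$ and $\beta$ are holomorphic, and
\[
\alpha(s,0)=G_\rho(s,0)=0.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the order of vanishing along $\{\rho=0\}$. Neither $\partial_s$ nor $\rho\partial_\rho$ decreases $\nu$, and $\nu(\phi_\rho)=\nu(\phi)-1$ whenever $\nu(\phi)<0$. Write
\[
-k:=\min\{\nu(\alpha),\nu(\beta),\nu(\chi)\}<0.
\]
By \eqref{eq:cod1} and \eqref{eq:cod2}, both $\nu(\alpha_\rho)$ and $\nu(\beta_\rho)$ are at least $-k$. Hence $\nu(\alpha),\nu(\beta)\geq1-k$, and so $\nu(\chi)=-k$.

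Choose a null vector $c$ for which $S$ is not identically zero, and apply Lemma \ref{lem:product} with $\xi=\eta=\rho\partial_\rho$. The right-hand side of \eqref{eq:product} has non-negative valuation. The left-hand side is $\rho^2(\beta^2/G^2+\chi^2)$, which has valuation $2-2k$. Thus $k=1$, and $\alpha,\beta$ are holomorphic. As $\nu(\chi)=-1$, equation \eqref{eq:gauss} now gives $\nu(\alpha)\geq1$, and equation \eqref{eq:cod1} gives $\nu(G_\rho)\geq1$.
\end{proof}

By a \emph{branch} of $\Pol(f)$ at a point we mean an irreducible component of its germ at that point.

\begin{lemma}\label{lem:geodesic}
Every branch of $\Pol(f)$ is a smooth complex geodesic.
\end{lemma}

\begin{proof}
We first check that the branch is a geodesic near its general point. This is clear if its tangent is everywhere null. Otherwise, near a general point it is smooth and non-null, and it coincides with $\{Q=0\}$. In Fermi coordinates, Lemma \ref{lem:straight} gives $G_\rho(s,0)=0$, so the geodesic curvature vanishes.

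Now parametrise the branch by a disc. Its tangent line extends holomorphically over the centre of the disc, and this lifts the branch to the projectivised tangent bundle. The lift is tangent to the geodesic foliation, so it lies in a single leaf. The branch is therefore the germ of a geodesic.
\end{proof}

\begin{lemma}\label{lem:transverse}
Every branch of $\Pol(f)$ at a point of $M$ meets $M$ transversally at that point.
\end{lemma}

\begin{proof}
Suppose not. Then the tangent line of the branch contains a non-zero real vector. By Lemma \ref{lem:geodesic}, the branch is the complexification, at $s=0$, of a unit speed geodesic $\gamma:\R\to M$. By analyticity, $Q\circ\gamma$ is identically zero.

The zero set of $Q$ in $M$ is a proper analytic subset of a compact surface, so it has finite length. A geodesic that is not periodic crosses itself only transversally, and hence at most countably often, so its image has infinite length. Thus $\gamma$ is periodic, with period $\ell>0$ say.

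As $M$ is oriented, the Fermi coordinates along $\gamma$ are $\ell$-periodic in $s$. For small $\varepsilon>0$ they extend to a local biholomorphism
\[
\{s\in\C/\ell\mathbb{Z}:|\operatorname{Im}s|<\varepsilon\}\times\{|\rho|<\varepsilon\}\longrightarrow M_\C,
\]
and we pull everything back by this map. The polar set of $h$ is analytic and contains an open piece of the annulus $\{\rho=0\}$, so it contains the whole annulus. Write $Q=\rho^jQ_0$, where $Q_0(s,0)$ is not identically zero. Choose $s_0$ so that $Q_0(s,0)$ has no zero on the circle $s_0+\R/\ell\mathbb{Z}$. Then Lemma \ref{lem:straight} applies on the product of a thin annulus about this circle with a small disc.

By \eqref{eq:frame} we have $F_s=F\Omega$, where
\[
\Omega=\begin{bmatrix}0&G_\rho&-\alpha/G\\-G_\rho&0&-\beta\\ \alpha/G&\beta&0\end{bmatrix}.
\]
By Lemma \ref{lem:straight}, $\Omega$ is holomorphic and its first column vanishes when $\rho=0$. Let $R(s,\rho)$, for $s\in s_0+[0,\ell]$, be the solution of $R_s=R\Omega$ with $R(s_0,\rho)=I_3$. It is continuous in $(s,\rho)$, and its first column $R_1$ satisfies $R_1(s,0)=(1,0,0)^T$ for all $s$.

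For $\rho\neq0$ we have $F(s,\rho)=F(s_0,\rho)R(s,\rho)$ and $f_s=GE_1$. As $f$ is $\ell$-periodic in $s$,
\[
0=F(s_0,\rho)^{-1}\int_{s_0}^{s_0+\ell}f_s(s,\rho)\,ds=\int_{s_0}^{s_0+\ell}G(s,\rho)R_1(s,\rho)\,ds.
\]
The last integral tends to $(\ell,0,0)^T$ as $\rho\to0$, a contradiction.
\end{proof}

\subsection{Excluding moving poles}

Let $f=P/Q$ now be an algebraic family on $(M,g)$ whose functions $P_k,Q_k$ have coordinates in $V$. Both $f$ and $h$ are meromorphic on $M_\C\times T$. Let $B_0\subset T$ be the finite set of parameters at which some $a_k$ has a pole or $Q(\cdot,t)$ is identically zero. The results of the previous subsection apply to $f_t$ for each $t\notin B_0$. Write $h_t$ for the second fundamental form of $f_t$, and define
\[
\Sigma:=\{t\in T\setminus B_0:\ \Pol(f_t)\cap M\neq\emptyset\}.
\]

\begin{lemma}\label{lem:open}
The set $\Sigma$ is open.
\end{lemma}

\begin{proof}
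Let $t_0\in\Sigma$ and let $t_n\to t_0$ in $T\setminus B_0$. It suffices to find a subsequence that lies in $\Sigma$. Choose $x\in\Pol(f_{t_0})\cap M$. By Lemmas \ref{lem:geodesic} and \ref{lem:transverse}, $\Pol(f_{t_0})$ contains an embedded complex geodesic $\gamma$ that meets $M$ transversally at $x=\gamma(0)$. We parametrise $\gamma$ affinely by a neighbourhood of a closed disc $D$ about $0$. Choose $z$ in the interior of $D$ such that, near $p:=\gamma(z)$, the set $\{Q(\cdot,t_0)=0\}$ coincides with the image of $\gamma$.

We claim that there are points $p_n\in\Pol(f_{t_n})$, for large $n$, with $p_n\to p$. If not, then along a subsequence $h_{t_n}$ is holomorphic on a fixed bidisc about $p$, with coordinates $(u,v)$ in which $\{Q(\cdot,t_0)=0\}$ is $\{v=0\}$. Away from $\{v=0\}$ the forms $h_{t_n}$ converge locally uniformly to $h_{t_0}$. By the maximum principle in the variable $v$, they are uniformly bounded near $p$. Thus $h_{t_0}$ is bounded near $p$, contradicting that $p\in\Pol(f_{t_0})$.

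By Lemma \ref{lem:geodesic}, there is a geodesic germ $\gamma_n$ in $\Pol(f_{t_n})$ with $\gamma_n(z)=p_n$. After rescaling the parameters about $z$ and passing to a subsequence, the velocities $\gamma_n'(z)$ converge to a non-zero vector at $p$. As $Q(\cdot,t_n)$ vanishes on $\gamma_n$, the function $Q(\cdot,t_0)$ vanishes on the limiting geodesic. By our choice of $p$, the limiting vector is therefore tangent to $\gamma$, and we may take it to be $\gamma'(z)$.

Geodesics depend continuously on their initial data. Hence for large $n$ the geodesic $\gamma_n$ is defined on $D$, and $\gamma_n\to\gamma$ uniformly there. By analytic continuation, $\gamma_n(D)\subset\Pol(f_{t_n})$. Transversal intersections persist under small perturbations, so $\gamma_n(D)$ meets $M$ for large $n$. For these $n$ we have $t_n\in\Sigma$.
\end{proof}

\begin{lemma}\label{lem:nomoving}
The family $f$ has no moving poles.
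\end{lemma}

\begin{proof}
Let $\Pi\subset M_\C\times T$ be the set of points where $h$ is not holomorphic, and let $\Sigma'\subset T$ be the projection of the compact set $\Pi\cap(M\times T)$. Then $\Sigma'$ is closed and $\Sigma\subset\Sigma'$. We first show that $\Sigma'\setminus\Sigma$ is finite.

Near each point of $M\times T$, every component of $h$ is a quotient $\phi/\psi$ of holomorphic functions such that $\{\phi=\psi=0\}$ has dimension at most one and has finitely many irreducible components. Cover $M\times T$ by finitely many such neighbourhoods. Let $B$ consist of $B_0$ and the finitely many $t$ for which one of these irreducible components lies in $M_\C\times\{t\}$.

Suppose $t\notin B$ and $(x,t)\in\Pi$, with $x\in M$. Then $\psi(x,t)=0$ for some component $\phi/\psi$ of $h$. The function $\psi(\cdot,t)$ is not identically zero near $x$, because $t\notin B_0$, so its zero set is a curve through $x$. As $t\notin B$, the function $\phi(\cdot,t)$ has only isolated zeros on this curve. Thus $x\in\Pol(f_t)$, and we conclude that $\Sigma\setminus B=\Sigma'\setminus B$.

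By Lemma \ref{lem:open}, this set is both open and closed in the connected surface $T\setminus B$. Since $M$ is compact, the admissible parameters form a non-empty open set, and none of them lies in $\Sigma$. Hence $\Sigma'\subset B$, i.e.~$h$ is holomorphic at every point of $M\times(T\setminus B)$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:rational}]
We may assume that some $V$-rational isometric immersion exists, in which case $g$ is analytic. We may also assume that $M$ is oriented, since pulling back to the orientation cover preserves $\dim V$, and two maps are congruent if and only if their pullbacks are.

Let $f_1,f_2$ be $V$-rational isometric immersions, given by pairs with nowhere zero denominators that lie in one irreducible component of $X(V,g)$. By Lemma \ref{lem:family}(i), they occur at admissible parameters of an algebraic family, and by Lemma \ref{lem:nomoving} this family has no moving poles. By Proposition \ref{prop:mean}, $h_1=h_2$ on the open set where the mean curvature of $f_1$ is non-zero. This set is not empty, as otherwise the coordinates of $f_1$ would be harmonic on a closed surface and hence constant. By analyticity $h_1=h_2$ on all of $M$, so $f_1$ and $f_2$ are congruent by Remark \ref{rem:bonnet}.

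The number of congruence classes is therefore at most the number of components of $X(V,g)$, which is bounded in Lemma \ref{lem:family}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rational}]
For each $d$, apply Theorem \ref{thm:rational} to the restrictions to $M$ of the polynomials of degree at most $d$. The bending meets only countably many congruence classes, so it is trivial by Lemma \ref{lem:countable}.
\end{proof}

\subsection{Constructing rational bendings in other settings}

Corollary \ref{cor:rational} needs both that $M$ is closed and that the ambient space is $\R^3$, even if minimal surfaces are set aside. To see this, define
\[
\sigma(\zeta):=\frac19\left(\frac{y^2}{2}-3y-\frac4y\right),\qquad y:=\sqrt3\,\zeta-1.
\]
Then
\[
\sigma'(\zeta)=\zeta\left(\frac{\zeta-\sqrt3}{\sqrt3\,\zeta-1}\right)^2,
\]
which has modulus $1$ on the unit circle $S^1$. Thus $\sigma$ is a rational isometric immersion of $S^1$ in $\C=\R^2$. Its curvature is $2-4/|\sqrt3\,\zeta-1|^2$, and the absolute value of this is greatest only at $\zeta=1$. It follows that
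\[
(\zeta,v)\mapsto\big(\sigma(e^{it}\zeta),v\big)
\]
is a non-trivial rational bending of the flat cylinder in $\R^3$ when $v\in\R$, and of the flat torus in $\R^4$ when $v\in S^1$. In both cases the surface slides along its own image. For the cylinder the poles move along the rulings, which are geodesics that do not close up, and so the proof of Lemma \ref{lem:transverse} does not apply.

\section{Questions regarding other algebraic bendings}\label{sec:questions}

The natural next class is that of \emph{Nash maps}, i.e.~analytic maps whose coordinates are algebraic functions.

\begin{question}
Is every bending of a closed real algebraic surface through Nash immersions trivial?
\end{question}

Theorem \ref{thm:rational} gives a positive answer when all members of the bending are quotients, with nowhere zero denominators, of polynomials in one countable collection of Nash functions. In general the branch curves in $M_\C$ may move with the parameter. Along a branch curve, equations \eqref{eq:gauss}--\eqref{eq:cod2} allow $\chi$ to grow like $\rho^{-1/2}$ without the curve being a geodesic, so the proof of Lemma \ref{lem:open} breaks down.

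\begin{question}
Can a closed tangent-continuous spline be bent through piecewise rational splines whose denominators vary?
\end{question}

For fixed denominators the answer is no, by Theorem \ref{thm:spline}(ii). When they vary, a pole may leave a patch through one of its sides, and we do not know whether it must then enter the adjacent patch.

\end{document}
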